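\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title[Resurgence of Orbifold Amplitudes]{Resurgence of Orbifold Amplitudes: A Gromov-Witten/Donaldson-Thomas Correspondence without Hard Lefschetz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\bS}{\mathbb S}\newcommand{\ii}{\mathrm i}
\newcommand{\cH}{\mathcal H}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}\newcommand{\cP}{\mathcal P}\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\fS}{\mathfrak S}
\newcommand{\sH}{\mathsf H}\newcommand{\sT}{\mathsf T}\newcommand{\sh}{\mathsf h}
\newcommand{\sR}{\mathsf R}\newcommand{\sB}{\mathsf B}\newcommand{\sw}{\mathsf w}
\newcommand{\Gp}{G_{\mathrm{pt}}}\newcommand{\up}{^{\uparrow}}\newcommand{\dn}{^{\downarrow}}
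\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that the genus expansion of the GW orbifold vertex of $[\C^3/G]$, with twisted point insertions, is Borel summable and resurgent for every finite abelian $G\subset SL_3(\C)$. Its Stokes automorphism is an explicit quantization of the DT orbifold vertex. The same formula holds in every curve class of every effective toric CY orbifold of dimension $3$. We deduce the large genus asymptotics of the GW invariants of $[\C^3/G]$.
\end{abstract}

\maketitle
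\tableofcontents

\section{Introduction}

\subsection{Summary of Results}

In \cite{Ro}, Ross reduced the Gromov-Witten theory of toric Calabi-Yau $3$-orbifolds to one local object, the GW orbifold vertex of $[\C^3/G]$. He conjectured that a change of variables and of basis carries it to the DT orbifold vertex of Bryan, Cadman and Young \cite{BCY}. The proven cases satisfy the hard Lefschetz condition. Most groups do not, beginning with $\Z_3$ acting by scalars. We show that for these groups even the reduced GW vertex diverges in the genus parameter $\lambda$, and that the DT vertex describes the divergence exactly.

Let $G\subset SL_3(\C)$ be finite abelian and put $\hbar=-\ii|G|\lambda$. We allow arbitrary insertions of twisted point classes, tracked by variables $u$. For an isolated singularity these are all the twisted classes of degree two. Non-isolated singularities also have twisted line classes, whose insertions we do not treat.\medskip

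\noindent\textbf{Definition \ref{def:stokes}:} From the generating functions of $G$-colored plane partitions we build an operator $\fS=1+O(\hbar^{-1}e^{-4\pi^2/\hbar})$ on functions of $u$. It quantizes the total wall-crossing automorphism of the McKay quiver.\medskip

\noindent\textbf{Theorem \ref{main}:} For every $G$ and all three legs $\vec\mu$, the GW vertex $V^\bullet_{\vec\mu}(u;\hbar)$ is Borel summable in every nonreal direction. Its Borel transform continues along every path avoiding $4\pi^2\Z$. The sums above and below the positive axis satisfy
\[
V^\bullet_{\vec\mu,+}=\fS\,V^\bullet_{\vec\mu,-}.
\]

The operator does not depend on the legs, so the formula glues.\medskip

\noindent\textbf{Theorem \ref{global}:} The same holds for the GW partition function of any effective toric CY $3$-orbifold in any curve class, with one factor $\fS$ for each fixed point.\medskip

The first term of $\fS$ gives the large genus behavior of triple Hurwitz-Hodge integrals. Write $e^{2\pi\ii a_i(h)}$ for the eigenvalues of $h\in G$, and let $\Gp$ index the twisted point classes.\medskip

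\noindent\textbf{Theorem \ref{large}:} Suppose $\Gp\neq\emptyset$, and let $h_1,\dots,h_n\in\Gp$ have product $1$. As $g\to\infty$,
\[
\la\mathbf 1_{h_1},\dots,\mathbf 1_{h_n}\ra_g\sim(-1)^{g-1+n}\,\frac{|G|\,e^{-\epsilon_G}}{2\pi^2}\left(\frac{|G|}{4\pi^2}\right)^{2g-2}\frac{(2g-2+n)!}{\prod_{k,i}\Gamma(1-a_i(h_k))},
\]
where $\epsilon_G=\frac{8\pi}{|G|}\sum_{h\in\Gp}\prod_i\sin\pi a_i(h)$.\medskip

\noindent\textbf{Theorem \ref{diverge}:} The reduced GW vertex converges for all $\vec\mu$ if and only if $[\C^3/G]$ is hard Lefschetz.

\subsection{Context and Motivation}

For transverse $A_n$ singularities, the vertex correspondence was proved by Ross and Zong and by Ross \cite{RZ,Ro2}. Brini and Ma have treated type $D$ \cite{BM}. Without hard Lefschetz, a crepant resolution contains compact divisors. The GW vertex is then computed by topological recursion \cite{FLZ}, and for $\Z_3$ it is related to local $\mathbb P^2$ in \cite{CI,LP}. These results work one genus at a time.

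The sum over all genera is the subject of a conjecture from physics: the topological string should be resurgent, with Borel singularities at central charges and with generalized DT invariants as Stokes constants \cite{CESV,GM,IM,AMP}. Iwaki and Mari\~no \cite{IM} proposed the Stokes operator of a single BPS state. Douaud and Kashani-Poor \cite{DK} observed that such operators represent the Lie algebra of Kontsevich and Soibelman \cite{KS}. The conjecture is known for $\C^3$ and the resolved conifold \cite{PS,ASTT}, where the series are explicit and the operators commute. Summability has also been proved in related problems for Painlev\'e equations \cite{AMNO}. For threefolds with compact divisors there is strong numerical evidence \cite{DK,DGG}, but we know of no proof in the literature.

Theorem \ref{main} proves the conjecture at the orbifold point. There all central charges of the McKay quiver have the same phase, so one Stokes ray carries the entire noncommuting DT spectrum. For $G=\Z_3$, the large genus behavior was predicted by Mari\~no and Miravitllas \cite{MM}.

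The proof uses several existing ideas. The Gaussian formula of Section \ref{sec:gauss} is a form of the results of \cite{Ey,FLZ}. The theta transform is the nonperturbative partition function of \cite{EM}. Its determinantal structure, and the Laplace operator of the appendix, follow \cite{ABDKS1,ABDKS2}. That tau functions should jump by generating functions of cluster transformations is a theme of \cite{CLT}. We compute the jump with the Malgrange form, as in \cite{Be}, and with a matrix refactorization of the kind used for periodic tilings in \cite{BD}.

\subsection{Organization of the Paper}

Section \ref{sec:prelim} defines $\fS$ and describes the mirror curve. Section \ref{sec:det} writes the vertex with empty legs as a determinant. Section \ref{sec:stokes} states the main theorem and proves it for empty legs. Section \ref{sec:legs} adds the legs, and Section \ref{sec:apps} gives the applications. Appendix \ref{app} proves Proposition \ref{formula}.

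\section{Preliminaries}\label{sec:prelim}

\subsection{The GW Vertex}\label{sec:gw}

Let $G\subset SL_3(\C)$ be a diagonal group of order $r$, and write its character group $G^*$ additively. The coordinate characters $\chi_1,\chi_2,\chi_3$ sum to zero. Let $m_i$ be the order of $\chi_i$, and write $\chi_i(h)=e^{2\pi\ii a_i(h)}$ with $0\le a_i(h)<1$. The twisted point classes $\mathbf 1_h$ are indexed by
\[
\Gp=\{h\in G:\ \text{all }a_i(h)>0,\ \textstyle\sum_i a_i(h)=1\}.
\]
The hard Lefschetz condition says that $\Gp$ is empty. For $h\in\Gp$ put $\Gamma_h^+=\prod_i\Gamma(a_i(h))$ and $\Gamma_h^-=\prod_i\Gamma(1-a_i(h))$.

Choose torus weights with $w_1+w_2+w_3=0$, generic in the sense that $w_1/w_2\notin\R$, and scale them so that $w_3=-1$. With $\hbar=-\ii r\lambda$ and $u=\sum_{h\in\Gp}u_h\mathbf 1_h$, the equivariant GW partition function of $[\C^3/G]$ is
\[
Z(u;\hbar)=\exp\sum_{2g-2+n>0}\frac{\lambda^{2g-2}\hbar^n}{n!}\la u,\dots,u\ra_{g,n}\ \in\C[u][[\hbar]].
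\]
Let $V^\bullet_{\vec\mu}(u;\hbar)$ be the disconnected vertex of \cite[Sections 3 and 5]{Ro} with insertions $\hbar u$, so that $V_\emptyset^\bullet=Z$. We use only the following about its definition. A disk of winding $d$ on the $i$th leg contributes a nonzero constant, a power of $\lambda$, and an insertion
\begin{equation}\label{disk}
\frac{\mathbf 1_k}{\sw-\psi},\qquad \sw=\frac{m_iw_i}{d},\qquad a_i(k)+\frac d{m_i}\in\Z.
\end{equation}
The only unstable term that depends on $u$ is the genus zero invariant of one disk and one class $\mathbf 1_h$, which is $\delta_{hk,1}/r$.

\subsection{The DT Vertex and the Stokes Operator}

Take variables $q_j$ for $j\in G^*$. The DT vertex with empty legs and corner color $j$ is the sum over plane partitions
\[
P_j(q)=\sum_\pi\ \prod_{(n_1,n_2,n_3)\in\pi}q_{j-n_1\chi_1-n_2\chi_2-n_3\chi_3}.
\]
It converges when all $|q_j|<1$. Let $b_{jk}=\sum_i(\delta_{j,k-\chi_i}-\delta_{j,k+\chi_i})$ be the skew form of the McKay quiver.

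\begin{lemma}\label{ham}
There is a unique series $\sH(q)=\sum_{d\neq0}\sH_dq^d$ such that the time one flow of
\[
\frac{d\log z_j}{dt}=q_j\frac{\partial\sH}{\partial q_j},\qquad \frac{d\log q_k}{dt}=\sum_jb_{jk}\frac{d\log z_j}{dt}
\]
multiplies each $z_j$ by $P_j(q)$. Its linear term is $\sum_jq_j$.
\end{lemma}

\begin{proof}
Uniqueness follows by induction on the degree. Consider a quiver with finite potential and no loops or $2$-cycles. By \cite[Theorems 1.1 and 1.4]{Br}, the ordered product of its wall-crossing automorphisms is a flow of this type. It multiplies $z_j$ by the generating function of Euler numbers of the moduli spaces of modules with a generator at $j$. For the McKay quiver, torus localization identifies this function with $P_j$.

This covers $\Z_n\times\Z_n$ for $n\ge3$. Any $G$ lies in such a group. Identify the variables whose colors agree on $G$, and divide $\sH$ by the index of $G$.
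\end{proof}

Put $p=e^{-4\pi^2/\hbar}$, always with $\log p=-4\pi^2/\hbar$. The central charge of the $j$th simple sheaf at the origin (compare \cite{Ir}) is quantized by
\begin{equation}\label{xi}
\xi_j=\log p-4\pi^2\sum_{h\in\Gp}\left(\frac{j(h)}{\Gamma^-_h}\,u_h-\frac{j(h)^{-1}}{r\,\Gamma_h^+}\,\frac{\partial}{\partial u_h}\right).
\end{equation}
Orthogonality of characters and the identity $\sum_i\sin2\pi a_i=4\prod_i\sin\pi a_i$ give $[\xi_j,\xi_k]=-2\pi\ii\,b_{jk}$. Hence the operators $e^{\xi_j}$ commute. Put $\hat q_j=-e^{\xi_j}$ if no $\chi_i$ is trivial, and $\hat q_j=e^{\xi_j}$ otherwise.

\begin{definition}\label{def:stokes}
The \emph{Stokes operator} of $G$ is
\[
\fS=\exp\widehat\sH,\qquad\widehat\sH=\frac1{2\pi\ii}\sum_d\sH_d\Big(1-\sum_jd_j\xi_j\Big)\hat q^{\,d}.
\]
We sum it as $\sum_{n\geq 0}\fS_n$, where $\fS_n$ has degree $n$ in $\hat q$.
\end{definition}

Each $\fS_n$ is $p^n$ times a finite combination of differential and difference operators in $u$, polynomial in $\hbar^{-1}$.

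\subsection{Borel Summation}

Let $\bS_\pm$ be the germs at $0$ of the sectors $|\arg\hbar\mp\pi/2|<5\pi/8$. A series $f$ in $\hbar$ is \emph{summable} if it is the Gevrey-$1$ expansion of holomorphic functions $f_\pm$ on $\bS_\pm$. Estimates are always locally uniform in parameters. We use three standard facts \cite{LR}.
\begin{itemize}
\item (Watson) The $f_\pm$ are unique. They are the Borel sums of $f$ in the directions $\pm\pi/2$.
\item (Ramis-Sibuya) If $f_\pm$ are asymptotic to $f$ in the ordinary sense and differ by $O(e^{-c/|\hbar|})$ on both overlaps, then $f$ is summable with these sums.
\item Summation commutes with products, exponentials, derivatives and integrals.
\end{itemize}

\subsection{The Mirror Curve}\label{sec:curve}

Put $X=e^s$ and $z=X/(1+X)$. Let $\Sigma$ be the $G^*$-cover of the $X$-sphere on which all the functions $z^{a_1(h)}(1-z)^{a_2(h)}$ are single valued. It is glued from copies of the strip $|\mathrm{Im}\,s|<\pi$ indexed by $j\in G^*$. The upper edge of sheet $j$ is attached to sheet $j+\chi_1$ on the left ($\mathrm{Re}\,s<0$), and to sheet $j-\chi_2$ on the right. The points over $X=0,\infty,-1$ are the \emph{punctures} of types $1,2,3$. Let $\ell_j$ be the real line in sheet $j$.

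For $h$ of age at most one, let $\omega_h=e^{-\pi\ii a_3}j(h)z^{a_1}(1-z)^{a_2}ds$ on sheet $j$. The $\omega_h$ with $h\in\Gp$ are a basis of $H^{1,0}(\Sigma)$, and we put $\omega_u=\sum u_h\omega_h$. On $H^1=H^1(\Sigma,\C)$ we use the pairing $(v,w)=\frac{\ii}{2\pi}\int v\wedge w$.

Let $\gamma_j$ be the closed curve that starts on sheet $j$ and crosses edges in this order: down on the left, up on the right, up on the left, down on the right. It is a lift of the Pochhammer contour, and in the $s$-plane it is a figure eight. It is simple when no $\chi_i$ is trivial. The real and complex beta integrals give
\begin{equation}\label{periods}
\oint_{\gamma_j}\omega_h=-\frac{4\pi^2j(h)}{\Gamma_h^-},\qquad(\omega_h,\overline{\omega_{h'}})=\delta_{h,h'}\frac{r\,\Gamma_h^+}{\Gamma_h^-}.
\end{equation}
Define $l_j\in H^1(\Sigma,2\pi\ii\Z)$ by $(\theta,l_j)=\oint_{\gamma_j}\theta$. By (\ref{periods}), the $l_j$ span $H^1$.

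Fix a theta characteristic $\kappa$. For $\theta\in H^1$, a \emph{$\theta$-spinor} is a multivalued meromorphic section of $\kappa$ with multipliers $\exp\oint\theta$. The lines $\ell_j$ cut $\Sigma$ into discs. So we can represent $\theta$ by jumps $\nu_j$ across them, linear in $\theta$, and then
\begin{equation}\label{bilinear}
(\omega,\theta)=\frac{\ii}{2\pi}\sum_j\nu_j\int_{\ell_j}\omega.
\end{equation}
Put $\nu=\diag(\nu_j)$. Write a $\theta$-spinor as $f(s)\sqrt{ds}$, with $f$ a vector indexed by the sheets. Then $f(s+2\pi\ii)$ equals $-Nf(s)$ on the left and $-N'f(s)$ on the right, where
\[
(Nf)_j=\pm e^{\nu_j}f_{j+\chi_1},\qquad N'=NM,\qquad(Mf)_j=\pm f_{j+\chi_3}.
\]

In a local coordinate $t$ at a puncture, the holomorphic spinors are spanned by the $t^k\sqrt{dt}$. Hence $N,N',M$ equal $e^{2\pi\ii\alpha_1},e^{2\pi\ii\alpha_2},e^{2\pi\ii\alpha_3}$, where on each $\chi_i$-orbit the matrix $\alpha_i$ has the eigenvalues $\frac{k+1/2}{m_i}-\frac12$, $0\le k<m_i$. These lie in $(-\frac12,\frac12)$ and sum to zero. Thus each $\alpha_i$ has zero diagonal, $N$ and $N'$ have finite order, and $(-M)^{m_3}=-1$.

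If there is no nonzero holomorphic $\theta$-spinor, the direct image of the spinor bundle is $\mathcal O(-1)^{r}$. The $\theta$-spinors are then $\Phi$ times vectors of rational spinors, for a matrix $\Phi(s)$ that is holomorphic and invertible on the strip. With $\sigma=s+\pi\ii$, the matrices
\begin{equation}\label{local}
e^{-\alpha_1s}\Phi,\qquad e^{-\alpha_2s}\Phi,\qquad\Phi_0=\sigma^{-\alpha_3}\Phi
\end{equation}
are holomorphic and invertible at $X=0,\infty,-1$ respectively. The Szeg\H o kernel is $S(s,t)=\Phi(s)\Phi(t)^{-1}/2\sinh\frac{s-t}2$.

\subsection{The Theta Transform}\label{sec:theta}

Write $\theta=\theta'+\theta''$ for the Hodge decomposition. Let $\vartheta(\theta'')$ be the canonical theta function of $\kappa$. It vanishes exactly when a holomorphic $\theta$-spinor exists. For $l\in H^1(\Sigma,2\pi\ii\Z)$,
\begin{equation}\label{quasi}
\vartheta(\theta''+l'')=\pm e^{-(l',\,\theta''+l''/2)}\vartheta(\theta'').
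\end{equation}
If $l$ is dual to a simple closed curve, the sign is minus the holonomy of $\kappa$ along it, measured in the tangent framing \cite{Mu,Jo}.

For $v\in H^1$ put
\[
\hat v=\partial_{v'}+(\omega_u,v),\qquad\nabla_v=\partial_v+(\theta',v),
\]
acting on functions of $\omega_u$ and of $\theta$ respectively. Both families have commutators $(v,w)$. The \emph{theta transform} is the linear map on $\C[u]$ that sends $1$ to $\vartheta$ and intertwines $\hat v$ with $\nabla_v$. Let $\tau(\theta;\hbar)$ be the transform of $Z$.

Transforms are quasi-periodic as in (\ref{quasi}). Such functions are sections of a hermitian line bundle on the real torus $H^1(\Sigma,\ii\R)/H^1(\Sigma,2\pi\ii\Z)$, with norm $|f|^2e^{(\theta',\theta'')}$. The adjoint of $\nabla_v$ is $\nabla_{\bar v}$. Therefore
\begin{equation}\label{inverse}
f\longmapsto\la f,\exp(\nabla_{\overline{\omega_u}})\vartheta\ra_{L^2}\big/\la\vartheta,\vartheta\ra_{L^2}
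\end{equation}
is a left inverse of the transform. It intertwines the operators, and it is continuous with values in entire functions of $u$.

\begin{lemma}\label{operators}
On quasi-periodic functions, $\xi_j$ acts as $\log p+\nabla_{l_j}$, and $\hat q_j$ acts as multiplication by
\[
q_j(\theta,\hbar)=p\,(MNM^{-1}N^{-1})_{jj}.
\]
\end{lemma}

\begin{proof}
The first claim is (\ref{periods}), since $l_j''=-\overline{l_j'}$. By (\ref{quasi}), $\exp\nabla_{l_j}$ is multiplication by $\pm\exp\oint_{\gamma_j}\theta$. A figure eight has rotation number zero. So when $\gamma_j$ is simple, this factor is minus the holonomy of $f_j$ along $\gamma_j$. That holonomy is $(N^{-1}N'NN'^{-1})_{jj}=q_j/p$. If some $\chi_i$ is trivial, then $H^1=0$ and one of $N,N',M$ is the identity, so $q_j=p$.
\end{proof}

From now on $P_j$ is evaluated at $q(\theta,\hbar)$. We extend $\nabla$ to the variable $\hbar$ by the ordinary derivative. The \emph{DT transformation} is
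\[
\sT(\theta,\hbar)=\Big(\theta-\frac1{2\pi\ii}\sum_j(\log P_j)\,l_j,\ \hbar\Big).
\]
It multiplies $q_k$ by $\prod_jP_j^{b_{jk}}$.

\section{The Vertex as a Determinant}\label{sec:det}

\subsection{A Gaussian Formula}\label{sec:gauss}

Define the Stirling series
\[
\Gamma^*(t,a)=\exp\sum_{k\ge1}\frac{(-1)^{k+1}B_{k+1}(a)}{k(k+1)\,t^k},\qquad\sR_h(\psi)=\prod_i\Gamma^*(w_i/\psi,a_i(h)).
\]
The function $x=\log(1+X)-w_1s$ has one critical point $s_*$ in the strip, at $z=w_1$. Let $o_j$ be its lift to sheet $j$, and write $x=x(s_*)+\zeta^2/2$. The formal Laplace transform $\omega\mapsto\check\omega$ at $o_j$ sends $\zeta^{2k}d\zeta$ to $(2k-1)!!\,\psi^k$ for $k\in\Z$, and sends odd powers to zero. It turns $\cD\omega=d(\omega/dx)$ into $\check\omega/\psi$.

Put $\tilde\hbar=\hbar\sqrt{w_1w_2}$. For $\varphi\in\zeta\C[[\zeta]]$ let
\[
\cT(\varphi)=\exp\sum_{g,n}\frac{\tilde\hbar^{2g-2}}{n!}\int_{\overline{\mathcal M}_{g,n}}\prod_{a=1}^n\Big(\psi_a\big(1-\sR_1(\psi_a)\big)+\tilde\hbar\,(d\varphi)\check{\ }(\psi_a)\Big).
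\]
Let $\sB$ be the fundamental symmetric bidifferential of $\Sigma$, normalized so that its class in each variable lies in $H^{0,1}$. Let $\E$ denote expectation, computed by Wick's rule, for Gaussian series $\varphi_j$ at the points $o_j$. The mean of $d\varphi$ is $\omega_u$, and its covariance is $\sB-\delta_{jk}\,d\zeta d\zeta'/(\zeta-\zeta')^2$.

\begin{lemma}\label{gauss}
$Z=\E\prod_j\cT(\varphi_j)$. This remains true if $u$ includes a multiple of the unit class.
\end{lemma}

\begin{proof}
By the theorems of Tseng \cite{Ts} and Jarvis-Kimura \cite{JK}, the descendant invariants of $[\C^3/G]$ are sums over graphs with vertices colored by $G^*$ (see \cite{FLZ} for this form). The weights are as follows.
\begin{itemize}
\item Vertices contribute the integrals in $\log\cT$.
\item An insertion $\hbar\mathbf 1_h\psi^k$ at a vertex of color $j$ gives $\hbar j(h)w^{a(h)}\sR_h(\psi)\psi^k$, where $w^{a}=w_1^{a_1}w_2^{a_2}e^{-\pi\ii a_3}$.
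\item An edge between colors $j$ and $k$ contributes $\tilde\hbar^2$ times
\begin{equation}\label{edge}
\frac1r\sum_{h\in G}\frac{j(h)}{k(h)}\,\frac{1-\sR_h(\psi)\sR_{h^{-1}}(\psi')}{\psi+\psi'}.
\end{equation}
\end{itemize}
Stirling's formula for the beta integral $\int_{\ell_j}e^{-x/\psi}\omega_h$ gives
\[
\tilde\hbar\,\check\omega_h=\hbar j(h)w^{a(h)}\sR_h.
\]
It is enough to check this for $0<w_1<1$. So the mean produces the insertions.

Let $\beta_j$ be $\sB/d\zeta$ with one argument at $o_j$. Comparing poles and cohomology classes gives
\begin{equation}\label{DB}
(\cD\otimes1+1\otimes\cD)\sB=-\sum_j\beta_j\otimes\beta_j.
\end{equation}
Write the Laplace transform of $\sum_kk(h)\beta_k$ at $o_j$ as $-j(h)\widetilde\sR_h/\psi$. By (\ref{DB}), the transformed covariance is (\ref{edge}) with $\widetilde\sR$ in place of $\sR$. Its regularity forces $\widetilde\sR_h(\psi)\widetilde\sR_{h^{-1}}(-\psi)=1$, and $\sR$ satisfies the same relation. If $h$ has age at most one, then
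\begin{equation}\label{Domega}
\cD\omega_h=-\sum_j\frac{\omega_h}{d\zeta}(o_j)\,\beta_j,
\end{equation}
so $\widetilde\sR_h=\sR_h$. Every other $h$ is the inverse of such an element.
\end{proof}

\subsection{Planes and Determinants}

Assume $\vartheta(\theta'')\ne0$. The spaces of formal spinors at $s_*$ and at $X=-1$ are
\[
\cH^*=\C^r((\zeta))[[\hbar]]\sqrt{d\zeta},\qquad\cH^3=\sigma^{\alpha_3}\C^r((\sigma))[[\hbar]]\sqrt{d\sigma}.
\]
Split $\cH=\cH^*\oplus\cH^3$ into regular and polar parts $\cH_+\oplus\cH_-$. Let $\cG$ be the space of series in $\hbar$ of $\theta$-spinors with poles only over these two points. Then also $\cH=\cH_+\oplus\cG$. Let $\Pi$ and $\Pi_0$ be the projections to $\cH_+$ along $\cG$ and along $\cH_-$.

A \emph{plane} is the graph of a map $\cH_+\to\hbar\cH_-$ with finitely many nonzero matrix entries at each order in $\hbar$. These entries are its affine coordinates. For a plane $\mathcal W$ put
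\[
D(\mathcal W)=\det\big(\Pi|_{\mathcal W}\circ(\Pi_0|_{\mathcal W})^{-1}\big).
\]
Let $\cP$ and $\cP_0$ be the projections to $\mathcal W$ along $\cG$ and along $\cH_-$. Since $\Pi=\Pi\cP$ and $\Pi_0=\Pi_0\cP_0$, for a continuous operator $\cA$ we have
\begin{equation}\label{first}
\frac d{dt}\Big|_{t=0}\log D(e^{t\cA}\mathcal W)=\tr\big((\cP-\cP_0)\cA\big).
\end{equation}
Such traces are finite sums at each order in $\hbar$, and are computed as residues of kernels on the diagonal.

By Kontsevich's theorem \cite{Ko}, $\cT$ is a KP tau function in the coefficients of $\varphi$. Let $W\subset\C((\zeta))[[\hbar]]\sqrt{d\zeta}$ be its plane, and let $\partial_x$ act on spinors through their coefficient of $\sqrt{dx}$. The Kontsevich-Witten plane is stable under $x$ and $\zeta-\tilde\hbar\partial_x$ \cite{KaS}. We obtain $\cT$ from the Kontsevich-Witten function by adding $(\zeta/\tilde\hbar-(s-s_*)/\hbar)\,dx$ to $d\varphi$. Therefore
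\begin{equation}\label{kacschwarz}
xW\subset W,\qquad(s-\hbar\partial_x)W\subset W.
\end{equation}
Indeed, at each order these inclusions are polynomial identities in the coefficients of the translation. So they may be checked for a nilpotent translation, which multiplies the plane by an exponential.

\begin{lemma}\label{fay}
$\tau=\vartheta\,\cT(0)^r\,D(W^r\oplus\cH^3_+)$.
\end{lemma}

\begin{proof}
Let $\mathfrak d=\sum_a(\mathsf p_a-\mathsf q_a)$, where each pair $\mathsf p_a,\mathsf q_a$ lies near one of the $o_j$. Define $v\in H^{0,1}$ by $(\omega,v)=\int_{\mathfrak d}\omega$. The theta transform of $\E\exp\int_{\mathfrak d}d\varphi$ is
\begin{equation}\label{fayid}
\exp\Big(\int_{\mathfrak d}\theta'+\tfrac12\mathrm{Var}\int_{\mathfrak d}d\varphi\Big)\vartheta(\theta''+v)=\vartheta(\theta'')\frac{\det S(\mathsf p_a,\mathsf q_b)}{\det S_{\rm loc}(\mathsf p_a,\mathsf q_b)}.
\end{equation}
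The equality is Fay's identity \cite{Fa}. Here $S_{\rm loc}$ is $\sqrt{d\zeta d\zeta'}/(\zeta-\zeta')$ within one disc and zero between different discs.

Apply the boson-fermion correspondence to (\ref{fayid}). The transformed expectation of a product of Schur polynomials in the $\varphi_j$ is then $\vartheta$ times the corresponding Pl\"ucker coordinate of $\cG$. The Schur coefficients of $\prod_j\cT(\varphi_j)/\cT(0)$ are the Pl\"ucker coordinates of $W^r$. The Cauchy-Binet formula completes the proof.
\end{proof}

We now replace $W$ by an explicit plane at the third puncture. Put
\[
\sh=\Gamma^*(\sigma/\hbar,\alpha_3+\tfrac12),\qquad D=D(\cH^*_+\oplus\sh\cH^3_+).
\]
A superscript $0$ denotes the \emph{reference problem}, in which $(N,M)$ is replaced by $(1,M)$ and $\Phi$ by $(1+X)^{\alpha_3}$. Let $Z_{\C^3}(\hbar)$ be $Z$ for the trivial group.

\begin{proposition}\label{formula}
There is a constant $c_0$ such that
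\[
\tau=e^{c_0\hbar}\,Z_{\C^3}(\hbar)^r\,\vartheta\,D/D^0.
\]
\end{proposition}

The proof is in Appendix \ref{app}.

\subsection{The Variation}

For an invertible matrix function $F$, write $F_s=F'F^{-1}$ and $F_\delta=(\delta F)F^{-1}$. Here the prime is $d/ds$, and $\delta$ is the differential in $(\theta,\hbar)$ at fixed $s$.

Solving order by order gives a unique $\Psi=\Phi Q$ with the following properties. The series $Q=1+O(\hbar)$ has coefficients rational in $X$ with poles only at $-1$, and $Q=1$ at $X=0$. The matrix $\Xi=\sh^{-1}\Phi_0Q$ is regular at $\sigma=0$. Let $\Psi_{\rm sc}$ be the solution for $r=1$ and $\Phi=1$. Explicitly,
\begin{equation}\label{scalar}
\log\Psi_{\rm sc}=\sum_{k\ge1}\frac{B_{2k}(1/2)}{(2k)!}(\hbar\partial_s)^{2k-1}\log(1+X).
\end{equation}

\begin{lemma}\label{variation}
$\displaystyle\nabla\log(\vartheta D)=\frac\ii{2\pi}\int_\R\tr(\Psi_s\,\delta\nu)\,ds-\Res_{\sigma=0}\tr(\Xi_s\,\sh_\delta)\,ds.$
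\end{lemma}

\begin{proof}
The kernel of $1-\cP$ is $\Psi(s)\Psi(t)^{-1}/2\sinh\frac{s-t}2$. The kernel of $1-\cP_0$ is the Cauchy kernel conjugated by $\sh\sigma^{\alpha_3}$. On the diagonal, their difference is conjugate to $\Xi_s$. So (\ref{first}) gives the $\hbar$-component.

When $\theta$ varies, $\delta\Pi=[\Phi_\delta,\Pi]$. Hence
\[
\delta\log D=-\tr\big(\Phi_\delta(\cP-\Pi)\big)=\Res_{\sigma=0}\tr\big(\Phi_\delta(\Psi_s-\Phi_s)\big)ds.
\]
The last trace equals $\tr(\Phi^{-1}\delta\Phi\,Q_s)$. It is single valued on $-2\pi\le\mathrm{Im}\,s\le0$, and it decays at both ends because the exponents lie in $(-\frac12,\frac12)$. Its value on the upper boundary exceeds that on the lower one by $\tr((\Psi_s-\Phi_s)\delta\nu)$. By Cauchy's theorem, $\delta\log D=\frac\ii{2\pi}\int_\R\tr((\Psi_s-\Phi_s)\delta\nu)\,ds$.

Finally, expand (\ref{fayid}) for one pair of points to first order. The diagonal entries of $\Phi_s\,ds$ form the holomorphic differential $\omega$ with $(\omega,v)=\nabla_v\log\vartheta$. Now use (\ref{bilinear}).
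\end{proof}

\section{The Stokes Formula}\label{sec:stokes}

\subsection{Statement}

\begin{theorem}\label{main}
Let $G\subset SL_3(\C)$ be finite abelian and let $V=V^\bullet_{\vec\mu}(u;\hbar)$.
\begin{enumerate}
\item $V$ is Borel summable in every nonreal direction, and its sums $V_\pm$ are entire in $u$.
\item For small $\hbar>0$ we have $V_+=\sum_n\fS_nV_-$. The series converges locally uniformly in $u$.
\item The Borel transform of $V$ continues analytically along every path from the origin that afterwards avoids $4\pi^2\Z$.
\end{enumerate}
\end{theorem}

The jump on the negative axis follows from $V(-u;-\hbar)=\pm V(u;\hbar)$. In this section we prove the theorem for $V=Z$.

\subsection{A Riemann-Hilbert Problem}

Put
\[
y=e^{2\pi\ii s/\hbar},\qquad K_\pm=\left(\frac{1+(My)^{\pm1}}{1+y^{\pm1}}\right)^{\pm1},\qquad J_\pm=NK_\pm.
\]
For $\hbar\in\bS_\pm$, let $\ell$ be one of the lines $e^{\pi\ii/4}\R$ and $e^{-\pi\ii/4}\R$, chosen so that $y^{\pm1}\to0$ at its left end. Orient it from left to right. Along $\ell$, the matrix $J_\pm$ goes from $N$ to $N'$. Write $F\up(s)=F(s+\pi\ii)$ and $F\dn(s)=F(s-\pi\ii)$.

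\begin{lemma}\label{rh}
Let $\vartheta(\theta'')\neq0$ and let $\hbar\in\bS_\pm$ be small. There is a matrix $Y=Y_\pm$, holomorphic and invertible on the closed strip between $\ell-\pi\ii$ and $\ell+\pi\ii$, such that
\[
Y\up=J_\pm Y\dn\ \text{ on }\ell,\qquad Y,\,Y^{-1}=O(e^{c|\mathrm{Re}\,s|})\ \text{ for some }c<\tfrac12.
\]
It is unique up to a constant right factor, and it does not depend on the choice of $\ell$. Suitably normalized, it is holomorphic in $(\theta,\hbar)$ and asymptotic to $\Psi/\Psi_{\rm sc}$ away from $\pm\pi\ii$. The same holds for each coefficient of its expansions at $X=0$ and $X=\infty$.
\end{lemma}

\begin{proof}
The quotient of two solutions is holomorphic in $X\in\C^*$ and grows more slowly than $|X|^{\pm1}$, so it is constant. If both lines are admissible, the functional equation continues $Y$ across the sector between them. There $J_\pm$ differs from the finite order matrix $N$ or $N'$ by $O(e^{-c'|s|/|\hbar|})$, so the growth condition persists.

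For existence, put
\[
G_1=\frac{\Gamma(\frac12+\alpha_3+\sigma/\hbar)}{\Gamma(\frac12+\sigma/\hbar)},\qquad G_2=\frac{\Gamma(\frac12-\sigma/\hbar)}{\Gamma(\frac12-\alpha_3-\sigma/\hbar)},
\]
\[
(G_{\rm up},G_{\rm low})=\begin{cases}\big(\hbar^{\alpha_3}G_1,\ (e^{\pi\ii}\hbar)^{\alpha_3}G_2\big)&\text{on }\bS_+,\\ \big((e^{\pi\ii}\hbar)^{\alpha_3}G_2,\ (e^{2\pi\ii}\hbar)^{\alpha_3}G_1\big)&\text{on }\bS_-.\end{cases}
\]
These two matrices are holomorphic and invertible for $\sigma$ above and below $\ell$ respectively. The reflection formula gives $G_{\rm low}G_{\rm up}^{-1}=K_\pm(\sigma)$. On $|\sigma|=1$, both are asymptotic to $\sigma^{\alpha_3}\sh/\Gamma^*(\sigma/\hbar,\frac12)$.

We look for $Y$ in the form
\[
Y(\sigma-\pi\ii)=G_{\rm up}\Phi_0\mathsf Q,\qquad Y(\sigma+\pi\ii)=NG_{\rm low}\Phi_0\mathsf Q\qquad(|\sigma|<1),
\]
with $Y=\Phi\mathsf Q$ elsewhere. Then $\mathsf Q$ must solve a Riemann-Hilbert problem on the $X$-sphere. Its contour consists of the circle $|\sigma|=1$ and the two tails of $\ell-\pi\ii$. On the circle the jump is $1+O(\hbar)$, with a full asymptotic expansion. On the tails it is $1+O(e^{-c'|s|/|\hbar|})$.

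In the coordinate $s$ the Cauchy kernel is $1/2\sinh\frac{s-t}2$, which is bounded on $L^2$ of this contour. So the usual Neumann series \cite{De} solves the problem, and it may be expanded term by term in $\hbar$. The expansion solves the formal problem that defines $\Psi/\Psi_{\rm sc}$. The jump on the tails is trivial to order $c'/|\hbar|$ at $X=0,\infty$, which gives the last claim.
\end{proof}

Put $\la A,B\ra=\tr AB-\frac1r\tr A\tr B$. Multiplying a matrix $F$ by a scalar function does not change pairings with $F_s$ or $F_\delta$. Define one-forms in $(\theta,\hbar)$ by
\[
\Omega_\pm=\frac\ii{2\pi}\int_\ell\la Y_s\up,J_\delta\ra\,ds.
\]
The integrals converge because $Y_s$ tends exponentially to $\alpha_1$ and $\alpha_2$, which have zero diagonal.

\begin{lemma}\label{asymp}
$\Omega_\pm-\Omega^0_\pm$ is asymptotic to $\nabla\log(\vartheta D/D^0)$ on $\bS_\pm$.
\end{lemma}

\begin{proof}
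We have $J_\delta=\delta\nu+NK_\delta N^{-1}$ and $\tr\delta\nu=0$. In the $\theta$-component, move the contour to the middle of the strip and compare with Lemma \ref{variation}.

In the $\hbar$-component, the tails are exponentially small. For $|s|<1$ the integrand is
\[
\la K_s+(G_{\rm up})_s,K_\delta\ra+\la(\Phi_0\mathsf Q)_s,K_\delta\ra.
\]
The first term is the same for the reference problem. In the second, write $K_\delta=(G_{\rm low})_\delta-(G_{\rm up})_\delta$ and move the two parts to the lower and upper half circles. The result is asymptotic to $-\Res\la\Xi_s,\sh_\delta\ra$. This differs from the residue in Lemma \ref{variation} by a term that depends only on $\det\Xi$ and $\det\sh$. These determinants also agree with those of the reference problem, up to a constant.
\end{proof}

\subsection{Plane Partitions}\label{sec:refactor}

Let $\hbar>0$ be small. Now $\uparrow$ and $\downarrow$ replace $y$ by $p^{1/2}y$ and $p^{-1/2}y$. Define
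\begin{gather*}
A_n=p^{n+1/2}N^{-n}MN^n,\qquad A'_n=p^{n+1/2}N'^{\,n}NN'^{\,-n-1},\\
L_+^{-1}=\cdots(1+yA_1)(1+yA_0),\qquad R_+=(1+y^{-1}A'_0)(1+y^{-1}A'_1)\cdots.
\end{gather*}
By construction,
\begin{equation}\label{plus}
L_+\up N(L_+\dn)^{-1}=N+N'y=R_+\up\,N'y\,(R_+\dn)^{-1}.
\end{equation}
The matrix $C=R_+^{-1}L_+$ is close to $1$ on $|y|=1$. So it has a unique opposite factorization $C=R_-^{-1}L_-$. Here $R_-$ is holomorphic and invertible on $|y|\le1$, the same holds for $L_-$ on $|y|\ge1$, and $L_-(\infty)=1$. Let $\mathrm W(C)$ be the Szeg\H o-Widom constant, the limit of the block Toeplitz determinants of $C$, or equally of $C^{-1}$ \cite{Wi}.

\begin{lemma}\label{refactor}
Put $\mathsf c=\diag(P_{j-\chi_3}/P_j)$. Then $\mathrm W(C)=\prod_jP_j$, $R_-(0)=\mathsf c^{-1}$, and
\begin{equation}\label{minus}
L_-\up N(L_-\dn)^{-1}=\big(N^{-1}+y^{-1}\mathsf c^{-1}N'^{-1}\mathsf c\big)^{-1}=R_-\up\,N'y\,(R_-\dn)^{-1}.
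\end{equation}
\end{lemma}

\begin{proof}
For $h\in G$, conjugation by $\diag(j(h))$ acts on $L_+$ and $R_+$ as
\begin{equation}\label{symmetry}
y\longmapsto\chi_3(h)\,y.
\end{equation}
By uniqueness it acts in the same way on $L_-$ and $R_-$. Let $\varepsilon_j$ be the standard basis of $\C^r$. For each $j$, all four matrices then preserve the span of the vectors $e_k=y^{-k}\varepsilon_{j+k\chi_3}$, $k\in\Z$. The operators $y^{-1}A'_b$ raise $k$ by one, and the $yA_a$ lower it. The definition of $q_j$ gives the hook weights
\[
(A_aA'_b)_{jj}=q_j\prod_{n=1}^aq_{j-n\chi_1}\prod_{n=1}^bq_{j-n\chi_2}.
\]

Let $\Delta_n(j)$ be the principal minor of $C^{-1}=L_+^{-1}R_+$ on $e_{-n},\dots,e_0$. By the Lindstr\"om-Gessel-Viennot lemma, it counts families of nonintersecting paths. The path from $e_{-k}$ to itself rises at factors $A'_{b_1},A'_{b_2},\dots$ and then falls at factors $\dots,A_{a_2},A_{a_1}$, where $a_1>a_2>\cdots$ and $b_1>b_2>\cdots$. Its weight is that of the partition with Frobenius coordinates $(a\,|\,b)$, placed at height $n_3=k$. The paths are disjoint exactly when these layers are nested. Hence $\Delta_n(j)\to P_j$. The block Toeplitz determinant is $\prod_j\Delta_n(j)$, which gives $\mathrm W(C)$.

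Compress $C^{-1}=L_-^{-1}R_-$ to the span of the $e_k$ with $k\le0$. This is the product of the two triangular compressions. So the $(0,0)$ entry of its inverse is $R_-(0)^{-1}_{jj}$. By Cramer's rule, it is also $\lim\Delta_{n-1}(j-\chi_3)/\Delta_n(j)=\mathsf c_j$.

Equation (\ref{plus}) gives $C\up N=N'y\,C\dn$, so the outer terms of (\ref{minus}) are equal. Since $C^{-1}$ is holomorphic on $\C^*$, so are $L_-^{-1}$ and $R_-$. The inverse of the left term is therefore holomorphic on $|y|\ge1$, with value $N^{-1}$ at infinity. The inverse of the right term is holomorphic on $|y|\le1$, except for a simple pole at $0$ with residue $\mathsf c^{-1}N'^{-1}\mathsf c$. This proves (\ref{minus}).
\end{proof}

Replacing $N'$ by $\mathsf c^{-1}N'\mathsf c$ preserves the relation $(-M)^{m_3}=-1$, and it multiplies $q_k$ by
\[
\frac{\mathsf c_k\,\mathsf c_{k-\chi_1-\chi_2}}{\mathsf c_{k-\chi_1}\mathsf c_{k-\chi_2}}=\prod_i\frac{P_{k-\chi_i}}{P_{k+\chi_i}}=\prod_jP_j^{b_{jk}}.
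\]
The $l_j$ span $H^1$. So after a diagonal conjugation, the middle term of (\ref{minus}) is a scalar multiple of $\sT^*J_-$.

We now normalize the four factors. Divide each by its value for $r=1$ and $N=N'=1$. Multiply $L_-$ and $R_-$ on the left by the diagonal matrix just mentioned. Write $N=gN_0g^{-1}$ and $N'=g'N'_0g'^{-1}$, with $g,g'$ diagonal and $N_0,N_0'$ independent of $\theta$. Multiply $L_\pm$ by $g$ and $R_\pm$ by $g'$ on the right. Then, for $J=J_+$ and for $J=\sT^*J_-$,
\begin{equation}\label{both}
J=L\up N_0(L\dn)^{-1}=R\up N_0'(R\dn)^{-1},
\end{equation}
and $C=R^{-1}L$ is the same in both cases.

The matrices $L_+,R_-$ are holomorphic and invertible for $\mathrm{Im}\,s>-\pi$, and $L_-,R_+$ for $\mathrm{Im}\,s<\pi$. All four are also regular at $s=\pm\pi\ii$. Cut the strip of Lemma \ref{rh} along the segment $[-\pi\ii,\pi\ii]$. For either sign, $L$ is regular on the left half and $R$ on the right half, and each tends to a diagonal matrix at its end.

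Put $U=L_+^{-1}Y_+$. The equation $U\up=N_0U\dn$ extends $U$ to the left half plane. Likewise $CU=R_+^{-1}Y_+$ extends to the right half plane. Uniqueness in Lemma \ref{rh} now gives, up to a constant right factor,
\begin{equation}\label{common}
Y_+=L_+U=R_+CU,\qquad\sT^*Y_-=L_-U=R_-CU.
\end{equation}

\subsection{The Jump}

Let $\mathrm{Mac}(p)=\prod_n(1-p^n)^{-n}$.

\begin{proposition}\label{jump}
$\displaystyle(\Omega_+-\Omega_+^0)-\sT^*(\Omega_--\Omega_-^0)=-\frac{\log p}{2\pi\ii}\,d\log\prod_j\frac{P_j}{\mathrm{Mac}(p)}.$
\end{proposition}

\begin{proof}
We treat $\Omega=\Omega_+$ and $\Omega=\sT^*\Omega_-$ together. Write $[f]=f\up-f\dn$ and $m=m_3$. Let $\ell_L$ and $\ell_R$ be the two halves of $\ell$.

\emph{Step 1: removing $Y$.} By (\ref{both}), $(Y_s-L_s)\up=J(Y_s-L_s)\dn J^{-1}$ and $L_\delta\up=J_\delta+JL_\delta\dn J^{-1}$. Hence
\[
\la Y_s\up,J_\delta\ra=\la L_s\up,J_\delta\ra+[\la Y_s-L_s,L_\delta\ra],
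\]
and similarly for $R$. Apply Cauchy's theorem on the two half strips. There is no contribution from infinity, because $\alpha_1$ and $\alpha_2$ have zero diagonal. We obtain
\begin{equation}\label{split}
\frac{2\pi}\ii\Omega=\int_{-\pi\ii}^{\pi\ii}\la U_s,C^{-1}\delta C\ra\,ds+\mathcal E,\qquad
\mathcal E=\int_{\ell_L}\mathsf a+\int_{\ell_R}\mathsf b-\int_{-\pi\ii}^{\pi\ii}\mathsf f,
\end{equation}
where
\[
\mathsf a=\la L_s\up,J_\delta\ra,\qquad\mathsf b=\la R_s\up,J_\delta\ra-[\la R_s,R_\delta\ra],\qquad\mathsf f=\la L_s,R_\delta\ra.
\]
The same relations give $\mathsf a-\mathsf b=[\mathsf f]$. The first term of (\ref{split}) is the same for both signs.

\emph{Step 2: evaluating $\mathcal E$.} Scalar factors do not affect $\mathsf a,\mathsf b,\mathsf f$, so we discard them. The variation $\delta\log y$ is proportional to $s$. By (\ref{symmetry}), each of the three functions therefore has the form $F_0(y^m)+sF_1(y^m)$.

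Expand $\mathsf f$ in a Laurent series on $|y|=1$, and write $\mathsf f=\mathsf f_L+\mathsf f_0+\mathsf f_R$. Here $\mathsf f_0$ has degree zero in $y$, while $\mathsf f_L$ decays along $\ell_L$ and $\mathsf f_R$ along $\ell_R$. Since $\mathsf f_0$ is linear in $s$, the difference $\varkappa=[\mathsf f_0]$ is independent of $s$. Put
\[
\mathsf k=\mathsf a-[\mathsf f_L]=\mathsf b+[\mathsf f_R]+\varkappa.
\]
Cauchy's theorem gives
\[
\mathcal E=\int_{\ell_L}\mathsf k+\int_{\ell_R}(\mathsf k-\varkappa)-2\pi\ii\,\mathsf f_0(0).
\]
The first expression for $\mathsf k$ is regular on the side of $|y|=1$ containing $\ell_L$, and the second on the other side. So the two coefficients of $\mathsf k$ are rational in $y^m$. The poles lie where $\det(1+My)=(1+y^m)^{r/m}$ vanishes. Moreover $\mathsf k\to0$ along $\ell_L$ and $\mathsf k\to\varkappa$ along $\ell_R$.

For the sign $+$, the polar part of $\mathsf k$ is that of $\la L_s\up,J_\delta\ra+\la L_s\dn,R_\delta\dn\ra$. The matrices $L\up$ and $R\dn$ are regular at the poles, and $J_\delta$ and $L_s\dn$ have simple poles. So $\mathsf k$ has simple poles, and the two limits force $\mathsf k=\varkappa/(1+y^{-m})$.

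For the sign $-$, the polar part is that of
\[
\mathsf a-\mathsf f\up=\la J_s,J_\delta\ra+\la L_s\dn,J^{-1}\delta J\ra-\la L_s\up,R_\delta\up\ra.
\]
Now $L\dn$ and $R\up$ are regular. All poles are simple, except in the summand $\la K_s,K_\delta\ra=-s\,\hbar^{-1}\delta\hbar\,\la K_s,K_s\ra$ of the first term. This summand decays at both ends. It is odd in $s$, because $M$ and $M^{-1}$ have the same spectrum. Thus $\mathsf k=\varkappa/(1+y^m)+\la K_s,K_\delta\ra$.

In both cases $\mathsf k(s)+\mathsf k(-s)=\varkappa$. The two integrals cancel, and
\[
\frac\ii{2\pi}\mathcal E=\mathsf f_0(0)=\CT\la L_s,R_\delta\ra=-\CT\la L^{-1}L',C^{-1}\delta C\ra.
\]
Here $\CT$ is the constant term in $y$, and $\delta$ is now taken at fixed $y$. The last equality uses $\CT\la L_s,L_\delta\ra=0$.

\emph{Step 3: Widom's formula.} For the two factorizations of $C$, Widom's formula \cite{Wi} (see also \cite{CGL}) states that
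\[
\delta\log\mathrm W(C)=\CT\tr\big((L_+^{-1}y\partial_yL_+-L_-^{-1}y\partial_yL_-)\,C^{-1}\delta C\big).
\]
Both sides are unchanged by the constant diagonal factors introduced above. Since $\partial_s=\frac{\log p}{2\pi\ii}\,y\partial_y$, we get
\[
\Omega_+-\sT^*\Omega_-=-\frac{\log p}{2\pi\ii}\,d\Big(\log\mathrm W(C)-\frac1r\log\mathrm W(\det C)\Big).
\]
The reference problem has the same $\det C$, and all its $q_j$ equal $p$. Subtract the two formulas and apply Lemma \ref{refactor}.
\end{proof}

\subsection{Proof for Empty Legs}\label{sec:proof}

By \cite{FP}, with $\zeta$ denoting the Riemann zeta function here,
\[
\log Z_{\C^3}=-\frac1{2\pi^2}\sum_{g\ge2}(2g-1)(2g-3)!\,\zeta(2g)\zeta(2g-2)\Big(\frac\hbar{4\pi^2}\Big)^{2g-2}.
\]
Expand both zeta values as Dirichlet series. Each term then has a rational Borel transform. The series is summable, and the residues give the jump $\frac1{2\pi\ii}\sum_{k,n}k^{-2}(1-kn\log p)p^{kn}$. The differential of this jump is $-\frac{\log p}{2\pi\ii}\,d\log\mathrm{Mac}(p)$.

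By Proposition \ref{formula} and Lemma \ref{asymp}, the forms
\[
\Theta_\pm=\Omega_\pm-\Omega_\pm^0+r\,d\log Z_{\C^3,\pm}+c_0\,d\hbar
\]
are asymptotic to $\nabla\log\tau$. By Proposition \ref{jump} and analytic continuation, on the right overlap of the sectors
\begin{equation}\label{jump2}
\Theta_+-\sT^*\Theta_-=-\frac{\log p}{2\pi\ii}\,d\log\prod_jP_j.
\end{equation}
So $\Theta_+-\Theta_-$ is exponentially small there. The inverse transpose of $Y_\pm(\theta,\hbar)$ is $Y_\mp(-\theta,-\hbar)$, so the same holds on the left overlap. By Ramis-Sibuya, $\nabla\log\tau$ is summable. Integrating in $\hbar$ and exponentiating shows that $\tau$ is summable off the theta divisor, with $\nabla\log\tau_\pm=\Theta_\pm$. The coefficients of $\tau$ are entire in $\theta$. So Cauchy's formula, on small circles that avoid the divisor, gives summability everywhere.

We now identify the jump. By Lemma \ref{operators}, $\widehat\sH$ acts as
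\[
\frac1{2\pi\ii}\Big(\sH-(\log p)\,E\sH-\sum_jq_j\frac{\partial\sH}{\partial q_j}\nabla_{l_j}\Big),\qquad E=\sum_jq_j\frac\partial{\partial q_j}.
\]
Let $\sT_t$ be the flow of its vector field. By Lemma \ref{ham},
\[
\sT_1=\sT,\qquad\int_0^1\sT_t^*(E\sH)\,dt=\log\prod_jP_j.
\]
Thus $\fS=\Lambda\,\sT^*$, where $\log\Lambda$ is a series in $p$ without constant term, with coefficients linear in $\log p$. From $[\nabla_v,\nabla_w]=(v,w)$ we compute $[\nabla,\widehat\sH]=-\frac{\log p}{2\pi\ii}\,d(E\sH)$. Integrating along the flow gives, for any function $f$,
\begin{equation}\label{jump3}
\nabla\log(\Lambda\,\sT^*f)-\sT^*\nabla\log f=-\frac{\log p}{2\pi\ii}\,d\log\prod_jP_j.
\end{equation}
Taking $f=1$ shows that $\log\Lambda$ converges for small $p$. By (\ref{jump2}) and (\ref{jump3}), $\tau_+/\Lambda\sT^*\tau_-$ is constant. It tends to $1$ as $\hbar\to0$, so
\begin{equation}\label{taujump}
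\tau_+=\Lambda\,\sT^*\tau_-=\sum_n\fS_n\tau_-.
\end{equation}
The sum is the Taylor expansion in $p$, with $\hbar$ and $\log p$ held fixed. It converges uniformly on the real torus. Applying (\ref{inverse}) proves (2).

Formula (\ref{taujump}) and its mirror image continue $\tau_+$ to $-\frac\pi2<\arg\hbar<\frac{3\pi}2$, with the same Gevrey expansion. The same applies to $\tau_-$. This proves (1).

For (3), let $\mathcal M$ be the space of series obtained from $V$ by applying polynomials in $\hbar^{-1}$, the $\xi_j$ and the $(\hat q_j/p)^{\pm1}$. By (1), their Borel transforms are holomorphic off the real axis. Multiplication by $p^n$ translates a Borel transform by $4\pi^2n$. A jump of size $O(e^{-c/\hbar})$ causes no discontinuity of the Borel transform on $(0,c)$. So by (2), the Borel transform of any element of $\mathcal M$ continues across each interval $(4\pi^2n,4\pi^2(n+1))$. The continuation is a finite sum of translates, by multiples of $4\pi^2$, of Borel transforms from $\mathcal M$. The same holds in the opposite direction, using $\fS^{-1}$, and on the negative axis. Induction on the number of crossings proves (3).\qed

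\section{Legs}\label{sec:legs}

At a puncture $v$ of type $i$, a branch of $t_v=e^{-x/m_iw_i}$ is a local coordinate. Extend the Gaussian field of Section \ref{sec:gauss} by series $\varphi_v\in t_v\C[[t_v]]$, using the same formulas for mean and covariance.

\begin{lemma}\label{legs}
$V^\bullet_{\vec\mu}$ is a $\C[\hbar^{\pm1}]$-linear combination of series $\E\big(F\prod_j\cT(\varphi_j)\big)$, where $F$ is a polynomial in the coefficients of the $\varphi_v$.
\end{lemma}

\begin{proof}
Consider a disk as in (\ref{disk}). The congruence there allows a nonzero combination $\rho$ of the functionals $\Res_vt_v^{-d}(\cdot)$, with $v$ of type $i$, such that $\eta=\rho(\sB)$ is proportional to $j(k)$ on sheet $j$. Integration by parts gives $\rho(\cD\omega)=-\rho(\omega)/\sw$. Applying $\rho$ to (\ref{DB}),
\[
\cD\eta-\eta/\sw=-\sum_j\rho(\beta_j)\beta_j.
\]
The right side is nonzero, because $e^{x/\sw}$ is not single valued. So we can scale $\rho$ to obtain $\tilde\hbar\check\eta=\hbar j(k)w^{a(k)}\sR_k/(\sw-\psi)$.

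A factor $\exp\rho(d\varphi)$ inside $\E$ translates $d\varphi$ by $\eta$. By the graph sum in Lemma \ref{gauss}, this inserts $\hbar\mathbf 1_k/(\sw-\psi)$. It also produces factors independent of $u$, and the factor $\exp\rho(\omega_u)$. By (\ref{Domega}), $\rho(\omega_h)=-r\delta_{hk,1}=\lambda^{-2}\hbar^2\delta_{hk,1}/r$. This is the unstable term of Section \ref{sec:gw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for all $\vec\mu$]
Let $\cG_W$ be the space of series of $\theta$-spinors that lie in $W$ at each $o_j$, have arbitrary poles at the punctures, and are regular elsewhere. Its affine coordinates form matrices $\cK_{vv'}$. They give the regular part at $v$ in terms of the polar part at $v'$, once a path from $v'$ to $v$ is chosen.

Repeat the proof of Lemma \ref{fay} with extra discs at the punctures, and take a Schur complement. With Lemma \ref{legs}, this shows that the theta transform of $V^\bullet_{\vec\mu}$ is $\tau f$. Here $f$ is a $\C[\hbar^{\pm1}]$-combination of products of entries of $\cK$ along closed chains of punctures. We claim that $f$ is summable and $f_+=\sT^*f_-$. Given the claim, (\ref{taujump}) holds for $\tau f$, and the rest of Section \ref{sec:proof} applies unchanged.

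First let $v$ and $v'$ have types in $\{1,2\}$. By Lemma \ref{move}, the elements of $\cG_W$ that are regular at the punctures of type $3$ are obtained by applying $\cF\Psi$ to vectors of rational spinors with poles at $0$ and $\infty$. At $X=0$, the operator $\cF$ is triangular in the basis $X^\beta$, with diagonal entries $e^{\hbar\beta^2/2w_1}$. By (\ref{intertwine}), it conjugates $\log(1+X)+\hbar\partial_s$ to $\log(1+X)-w_1\hbar\partial_x$. Both operators are triangular with distinct eigenvalues $\hbar\beta$, so their eigenvectors have coefficients in $\C[\hbar^{-1}]$. Hence the entries of $\cF$ are convergent in $\hbar$. The same argument applies at $X=\infty$. The coefficients of $\Psi_{\rm sc}$ at both points converge by (\ref{scalar}).

Each entry of $\cK_{vv'}$ is therefore a polynomial in the expansion coefficients of $(\Psi/\Psi_{\rm sc})^{\pm1}$ at $X=0,\infty$, taken in the frames $g,g'$. This polynomial has convergent coefficients independent of $\theta$, and it is invariant under constant right factors. Substituting $Y_\pm$ gives functions with the required expansion, by Lemma \ref{rh}.

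At their respective ends, $L_\pm$ and $R_\pm$ are constant up to $O(e^{-c|s|/\hbar})$. So by (\ref{common}), $Y_+$ and $\sT^*Y_-$ have the same expansion coefficients in the frames given by these constants. By Lemma \ref{refactor}, passing from the first pair of frames to the second multiplies the transport along $\ell_j$ by $P_{j-\chi_3}/P_j$. The line $\ell_j$ is crossed by $\gamma_j$ and $\gamma_{j-\chi_3}$, in opposite directions, and by no other $\gamma_k$. So this change amounts to cutting the local system along each $\gamma_j$ and regluing it with the factor $P_j$. With $\sT$ realized in this way, Ramis-Sibuya shows that $\cK_{vv'}$ is summable and
\begin{equation}\label{Kjump}
\cK_{vv',+}=\sT^*\cK_{vv',-}.
\end{equation}

Now permute the three axes cyclically. The curve $\Sigma$ and the oriented cycles $\gamma_j$ are unchanged, up to a translation of the labels. Before we scale the weights, $W$ is the unique plane stable under $x$ and $s/w_3+\hbar\partial_x$ (see the proof of Lemma \ref{move}). The permutation changes $s/w_3$ only by an affine function of $x$. So $W$, $\cK$ and the regluing rule are unchanged. Hence (\ref{Kjump}) holds for every pair of punctures, and the claim follows.
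\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Toric Calabi-Yau Orbifolds}

Let $\mathcal Y$ be an effective toric CY $3$-orbifold. At each fixed point $e$, with isotropy group $G_e$, insert twisted point classes with variables $u_e$, scaled as in Section \ref{sec:gw}. Let $\fS^{(e)}$ be the Stokes operator of $G_e$. Let $Z_\beta$ be the disconnected GW partition function of $\mathcal Y$ in the class $\beta$.

\begin{theorem}\label{global}
$Z_\beta$ is Borel summable in $\lambda$ in every direction that is not imaginary. For $\lambda\in\ii\R_{>0}$ small,
\[
Z_{\beta,+}=\Big(\prod_e\fS^{(e)}\Big)Z_{\beta,-}.
\]
\end{theorem}

\begin{proof}
By the gluing theorem of \cite[Sections 4 and 5]{Ro}, $Z_\beta$ is a finite linear combination of products $\prod_eV^\bullet_{\vec\mu_e}(u_e)$, for any choice of CY weights. Choose generic weights and apply Theorem \ref{main} to each factor.
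\end{proof}

\subsection{Large Genus Asymptotics}

\begin{theorem}\label{large}
Suppose $\Gp\ne\emptyset$. Let $n\ge0$, and let $h_1,\dots,h_n\in\Gp$ have product $1$. Then
\[
\la\mathbf 1_{h_1},\dots,\mathbf 1_{h_n}\ra_g=(-1)^{g-1+n}\frac{r\,e^{-\epsilon_G}}{2\pi^2}\Big(\frac r{4\pi^2}\Big)^{2g-2}\frac{(2g-2+n)!}{\prod_k\Gamma^-_{h_k}}\big(1+O(1/g)\big),
\]
where $\epsilon_G=\frac{8\pi}r\sum_{h\in\Gp}\prod_i\sin\pi a_i(h)$.
\end{theorem}

\begin{proof}
We have $\fS_1=-\frac1{2\pi\ii}\sum_j(1-\xi_j)e^{\xi_j}$ and $Z_-=1+O(\hbar)$. Also $e^{au+b\partial_u}1=e^{au+ab/2}$. So Theorem \ref{main} gives
\begin{equation}\label{oneinst}
\log Z_+-\log Z_-=\frac{2\pi\ii\,p}\hbar\,e^{-\epsilon_G}\bigg(\sum_j\exp\Big(-4\pi^2\sum_h\frac{j(h)u_h}{\Gamma_h^-}\Big)+O(\hbar)\bigg).
\end{equation}
Let $f$ be the derivative of $\log Z$ in $u_{h_1},\dots,u_{h_n}$ at $u=0$, and put $k=2g-2+n$. The coefficient of $\hbar^k$ in $f$ is $(-1)^{g-1}r^{2-2g}$ times the invariant. By the Cauchy-Heine formula \cite{LR} and parity, it is also
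\[
\frac{2}{2\pi\ii}\int_0^\varepsilon(f_+-f_-)\,\hbar^{-k-1}d\hbar+O(\varepsilon^{-k}).
\]
Substitute (\ref{oneinst}) and use $\int_0^\infty p\,\hbar^{-k-2}d\hbar=k!/(4\pi^2)^{k+1}$.
\end{proof}

\begin{remark}
For $[\C^3/\Z_3]$ we have $\epsilon_G=\pi\sqrt3$. The unmarked invariants of genus $4$ and $5$ listed in \cite{BC} are about $1.45$ and $1.34$ times the leading term.
\end{remark}

\subsection{The Hard Lefschetz Condition}

\begin{theorem}\label{diverge}
The reduced vertex $V^\bullet_{\vec\mu}/V^\bullet_\emptyset$ converges in $\lambda$ for all $\vec\mu$ if and only if $[\C^3/G]$ is hard Lefschetz. Otherwise, there is a divergent coefficient with one disk and one insertion.
\end{theorem}

\begin{proof}
If $\Gp=\emptyset$, then $\fS$ is a scalar. So the two sums of the quotient agree on both overlaps, and the quotient converges.

If $h\in\Gp$, take one disk with $k=h^{-1}$ in (\ref{disk}). Up to a monomial factor, the quotient is $f=u_h+O(\hbar)$. The operator $e^{\xi_j}$ translates $u_h$ by $4\pi^2j(h)^{-1}/r\Gamma_h^+$. So $f_+-f_-$ is given by (\ref{oneinst}), with the $j$th summand multiplied by this number. The coefficient of $u_h$ in the resulting sum is nonzero. Hence the coefficient of $u_h$ in $f$ has a nonzero jump, and it diverges.
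\end{proof}

In particular, without hard Lefschetz that coefficient is not the expansion of any rational function of $e^{\ii\lambda}$.

\appendix
\section{Moving the Plane to a Puncture}\label{app}

We prove Proposition \ref{formula}. The definitions of Section \ref{sec:det} make sense for any $n\times n$ matrix $\Phi$ with the local behavior (\ref{local}) and diagonalizable $\alpha_i$. We work in this generality.

\subsection{The Laplace Operator}

Consider the stationary phase expansion at $t=s$ of
\[
\int\exp\Big(\frac1\hbar\int_s^t\big(x(t')-x(s)\big)dt'\Big)f(t)\,dt.
\]
Divide it by its leading Gaussian factor, and call the result $\cF f$. Then $\cF=1+O(\hbar)$. Its coefficients are differential operators in $\partial_s$, rational in $X$, with poles only at $s_*$ and $X=-1$. So $\cF$ acts on spinors $f\sqrt{ds}$ and preserves $\cG$. Integration by parts, differentiation in $s$ and translation in $t$ give
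\begin{equation}\label{intertwine}
\cF^{-1}x\cF=x+\hbar\partial_s,\quad\ \cF^{-1}(s-\hbar\partial_x)\cF=s,\quad\ \cF^{-1}e^x\cF=e^{\frac1\hbar\int_s^{s+\hbar}x}\,e^{\hbar\partial_s}.
\end{equation}

\begin{lemma}\label{move}
$\cF(\cH_+^*\oplus\sh\cH^3_+)=W^n\oplus\cH^3_+$.
\end{lemma}

\begin{proof}
We may assume $n=1$ and $\alpha_3=a$. A plane that is stable under multiplication by $s$ is a module over the local power series ring. So it has the form $k\cH_+$, where $k-1$ is purely polar in the coordinate $s$.

By (\ref{kacschwarz}) and (\ref{intertwine}), $\cF^{-1}W$ is stable under $s$ and $\hbar\partial_s$. So it is $k\cH^*_+$, and it contains the purely polar element $\hbar k'$. Hence $k=1$. This also shows that (\ref{kacschwarz}) determines $W$.

At the puncture, $x=\log\sigma+(\text{regular})$. So $\cH_+^3$ is stable under $e^x$ and $\sigma-\hbar\partial_x$. The latter acts on the rank one quotient $\cH^3_+/e^x\cH_+^3$ by $-\hbar(a+\frac12)$. Therefore $\cF^{-1}\cH_+^3=k\cH_+^3$, and $\cF^{-1}e^x\cF$ maps this plane onto its multiple by $\sigma+\hbar(a+\frac12)$. It follows that
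\[
\exp\Big(\frac1\hbar\int_\sigma^{\sigma+\hbar}\log t\,dt\Big)\,\frac{k(\sigma+\hbar)(\sigma+\hbar)^a}{k(\sigma)\,\sigma^a}=\sigma+\hbar(a+\tfrac12)
\]
up to a regular unit. The unit is $1$, because both sides are $\sigma(1+\text{polar})$. This is the functional equation of the Stirling series, and it forces $k=\sh$.
\end{proof}

\subsection{Locality}

\begin{lemma}\label{locality}
There are series $f_1,f_2,f_3\in\hbar\C[a][[\hbar]]$, independent of $n$ and $\Phi$, such that
\[
\log D(W^n\oplus\cH^3_+)-\log D=\tr\big(f_1(\alpha_1)+f_2(\alpha_2)+f_3(\alpha_3)\big).
\]
\end{lemma}

\begin{proof}
Put $\cA=\log\cF$, and apply (\ref{first}) along the planes $e^{t\cA}(\cH_+^*\oplus\sh\cH^3_+)$ for $0\le t\le1$. The derivative of $\log D$ is
\[
\tr(\cP-\Pi)\cA+\tr(\Pi-\Pi_0)\cA+\tr(\Pi_0-\cP_0)\cA.
\]
The operator $\cP-\Pi$ kills $\cG$ and has image in $\cG$, and $\cA$ preserves $\cG$. So the first trace vanishes. The third is a sum of universal terms over the eigenvalues of $\alpha_3$.

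The second is minus the sum of the residues of $\tr\cA(S-S_{\rm loc})$ on the diagonal, at $s_*$ and $X=-1$. Here $S_{\rm loc}$ is the kernel of $1-\Pi_0$. Write $S_0=1/2\sinh\frac{s-t}2$. The contribution of $S_0-S_{\rm loc}$ is again a universal sum over the eigenvalues of $\alpha_3$. The restriction of $\tr\cA(S-S_0)$ to the diagonal is a rational one-form. So its two residues sum to minus its residues at $X=0$ and $X=\infty$. At those points, $\tr\Phi(s)\Phi(t)^{-1}$ tends to $\tr e^{\alpha_1(s-t)}$ and $\tr e^{\alpha_2(s-t)}$. The residues there are therefore universal sums over the eigenvalues of $\alpha_1$ and $\alpha_2$.
\end{proof}

\subsection{Proof of the Formula}

Take $n=1$ and $\Phi=X^\alpha(1+X)^a$, with exponents $(\alpha,\alpha+a,a)$. The proof of Lemma \ref{fay} applies, with Cauchy's determinant in place of Fay's. It shows that $\cT(0)D(W\oplus\cH_+^3)$ is the expectation of $\cT$ on the sphere with mean
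\[
d\log\Phi=a\,dx+(\alpha+aw_1)\,ds.
\]
The form $dx$ has zero Laplace transform, and by Lemma \ref{gauss} the form $ds$ inserts the unit class of $\C^3$. By the string equation, the logarithm of the expectation agrees with $\log Z_{\C^3}$ except at order $\hbar$.

Changing $\alpha$ adds a constant to $\Xi_s$, and the residue of $\log\sh$ is linear in $\hbar$. So by the $\hbar$-component of Lemma \ref{variation}, $\log D$ depends on $\alpha$ only at order $\hbar$. Write $D_a$ for $D$ at $\alpha=0$. Apart from terms linear in $\hbar$, Lemma \ref{locality} now reads
\[
\log\cT(0)+f_1(\alpha)+f_2(\alpha+a)+f_3(a)=\log Z_{\C^3}-\log D_a.
\]
The right side does not involve $\alpha$, so $f_1$ and $f_2$ are affine at these orders.

Return to the matrix $\Phi$ of Section \ref{sec:curve}, for which all $\tr\alpha_i=0$. Put $\alpha=0$ in the last equation and sum over the eigenvalues $a$ of $\alpha_3$. Since $\prod_aD_a=D^0$, we get
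\[
r\log\cT(0)+\sum_i\tr f_i(\alpha_i)=r\log Z_{\C^3}-\log D^0+c_0\hbar,
\]
with $c_0$ independent of $\theta$. Lemmas \ref{fay} and \ref{locality} now give Proposition \ref{formula}.\qed

\end{document}
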